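\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[colorlinks=false]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\term}{\mathscr{T}}
\newcommand{\hu}{\hat u}
\newcommand{\ha}{\hat a}
\DeclareMathOperator{\sign}{sign}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{estimate}{Estimate}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
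\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[The sharp rate for general monotone methods]
{The sharp convergence rate of general monotone difference methods for
degenerate convection-diffusion equations in several space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We study the full class of monotone, conservative and consistent difference
methods for strongly degenerate, anisotropic convection-diffusion equations.
The stencil is arbitrary and the numerical fluxes need not split. For $BV$ data
and smooth numerical diffusion fluxes, we prove that the local $L^1$ error is
$\cO(h^{1/3})$ in every space dimension $d$, where $h$ is the grid size. The
constant does not depend on a lower bound for the diffusion. We also prove that
the exponent $1/3$ cannot be improved when $d\ge2$. Thus Kuznetsov's theorem,
that all monotone methods for conservation laws converge at the rate $1/2$, does
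not extend to the parabolic setting. More generally, for numerical diffusion
fluxes of class $C^{1+\alpha}$, $0<\alpha\le2$, the sharp rate for $d\ge 2$ is
$\alpha/(2+2\alpha)$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Convection-diffusion equations often have to be solved in regimes where the
diffusion is weak, or is switched off on part of the range of the solution. An
error estimate is useful in such regimes only if it does not rely on a lower
bound for the diffusion. For conservation laws the theory of monotone difference
methods is complete in this respect: all such methods converge, and the best
rate valid for all of them is known. The purpose of this paper is to find the
corresponding statement in the presence of degenerate diffusion.

We consider the Cauchy problem
\begin{equation}\label{eq:CD}
  \begin{cases}
    \partial_tu+\nabla\cdot f(u)=\nabla\cdot\bigl(a(u)\nabla u\bigr),
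    &(t,x)\in\Pi_T=(0,T)\times\R^d,\\
    u(0,x)=u_0(x),&x\in\R^d,
  \end{cases}
\end{equation}
where $u_0$ is bounded and integrable, $f\in C^1(\R;\R^d)$, and $a$ is a
continuous function with values in the symmetric nonnegative $d\times d$
matrices. The matrix $a(u)$ may be singular, or zero, on whole intervals. The
choice $a=A'\,\mathrm{Id}$ gives the isotropic diffusion term $\Delta A(u)$.
Solutions can develop shocks and must be understood in the entropy sense.
Well-posedness is due to Kru\v{z}kov \cite{Kruzkov} for $a=0$, to Carrillo
\cite{Carrillo} for isotropic diffusion, and to Chen and Perthame
\cite{ChenPerthame} in general.

For conservation laws, Crandall and Majda \cite{CrandallMajda} proved the
convergence of every monotone, conservative and consistent method with a fixed
stencil and Lipschitz fluxes. Kuznetsov \cite{Kuznetsov} proved an estimate of
the form
\begin{equation}\label{eq:rate}
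  \norm{u_h(t)-u(t)}_{L^1}\le Ch^\gamma\qquad(u_0\in BV),
\end{equation}
with $\gamma=1/2$, and this exponent is optimal \cite{Sabac}. Here $u_h$ is the
numerical solution and $h$ is the grid size. Neither result asks for any further
structure of the method.

For \eqref{eq:CD} the literature deals with particular methods. Convergence is
proved in \cite{EvjeKarlsen,KarlsenRisebro,EGHM,ABK,EFG}, among other places.
Error estimates have been derived for the semi-discrete method
\begin{equation}\label{eq:standard}
  \partial_tu_h+\sum_{i=1}^dD^i_-F^i\bigl(u_h,u_h(\cdot+he_i)\bigr)
  =\sum_{i=1}^dD^i_-D^i_+A(u_h)
\end{equation}
and its relatives, where $D^i_\pm$ are one-sided difference quotients and
$F^i(p,q)=F^i_1(p)+F^i_2(q)$ is a monotone flux. In one dimension, Karlsen,
Koley and Risebro \cite{KKR} obtained $\gamma=1/11$, and Karlsen, Risebro and
Storr{\o}sten \cite{KRS1} obtained $\gamma=1/3$. In several dimensions the
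latter authors proved a local estimate with $\gamma=2/(19+d)$ \cite{KRS2}. That
paper, which is our starting point, leaves the optimal exponent open. For linear
equations the rate is $1/2$ \cite{ChenKarlsen}.

These error estimates use the fact that the numerical fluxes \emph{split} into
sums of functions of single grid values. Monotone methods need not have this
form. The composition of two explicit monotone steps, as in dimensional
splitting, is monotone and conservative but in general does not split. Another
example, for a smooth scalar coefficient $a$, is the diffusion flux
$h^{-1}P(p,q)$ with
\begin{equation}\label{eq:averaged}
  P(p,q)=\tfrac12\bigl(a(p)+a(q)\bigr)(q-p)+\lambda(q-p)^3 .
\end{equation}
For $\lambda=0$ this is the common averaged-coefficient flux, which need not be
monotone. It is monotone for $\lambda\ge\sup\abs{a''}/12$, because
$(a')^2\le2a\sup\abs{a''}$.

In this paper we treat all methods of the form
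\begin{equation}\label{eq:general}
  \partial_tu_h+\sum_{i=1}^dD^i_-\Bigl(F^i[u_h]-\frac1hP^i[u_h]\Bigr)=0,
\end{equation}
where $F^i$ and $P^i$ are functions of finitely many neighbouring grid values.
We assume only consistency, monotonicity and regularity of the fluxes. If $F^i$
is Lipschitz, $P^i\in C^{1+\alpha}$ and $f\in C^{1+\alpha/2}$ with
$0<\alpha\le2$, we prove the local version of \eqref{eq:rate} with
\begin{equation}\label{eq:gamma}
  \gamma=\frac{\alpha}{2+2\alpha}
\end{equation}
in every dimension (Theorem~\ref{thm:upper}). For every $d\ge2$ and every
$\alpha$, we prove that this exponent is sharp (Theorem~\ref{thm:lower}). The
example with $\alpha=2$ has a polynomial diffusion flux, so more smoothness does
not help:
\begin{quote}
\emph{In two or more space dimensions, the optimal $L^1$ convergence rate for
the class of smooth monotone methods is $1/3$, and not $1/2$.}
\end{quote}
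We know of no earlier published error estimate for the class
\eqref{eq:general}.

Two comments delimit these results. First, for \eqref{eq:standard} we obtain the
rate $1/3$ in all dimensions if $f'$ and $A''$ are Lipschitz, and $1/4$ if $f'$
and $A'$ are. The theorem of \cite{KRS2} needs only $f,A\in C^1$, so it is not
contained in ours. Second, the lower bound concerns the class as a whole. It
does not exclude a better rate for a particular member such as
\eqref{eq:standard}, or for $d=1$.

Let us outline the proof of the error estimate. Suppose that
$a=\frac12\sum_k\sigma_k^2\,k\otimes k$, where $k$ runs through the stencil. Let
$\omega_r$ be a mollifier of width $r$, and let $\beta$ be the absolute value
smoothed on the scale $\delta$. For two exact solutions $u$ and $v$, the time
derivative of $\iint\omega_r(x-y)\beta(v(x)-u(y))\,dx\,dy$ equals, up to small
terms,
\begin{equation}\label{eq:square}
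  -\frac12\iint\omega_r\,\beta''(v-u)\sum_k
  \bigl(\sigma_k(v)\,k\cdot\nabla v-\sigma_k(u)\,k\cdot\nabla u\bigr)^2\,dx\,dy .
\end{equation}
This is the mechanism of \cite{CockburnGripenberg,ChenPerthame,ChenKarlsen}. If
$v$ is a numerical solution, the square is spoiled in two ways. The function
$\beta''$ varies between neighbouring grid values, which is the difficulty met
in \cite{KRS2}. In addition, the part of the flux that does not split produces
terms with no sign.

We do not estimate these defects. Instead we add to the method a nonlinear
artificial viscosity that dominates them pointwise. It also contains a penalty
term, which forces neighbouring grid values to differ by at most $2\delta$. The
viscosity can be very large at individual grid points, but the energy inequality
shows that its flux has $L^1$ norm $\cO(\delta^\alpha+h/\delta)$. By Kuznetsov's
argument, in the spirit of \cite{BouchutPerthame}, a dissipative flux of size
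$\eta$ changes the solution by $\cO(\sqrt\eta)$. The choice
$\delta^{1+\alpha}=h$ gives \eqref{eq:gamma}. Bounding flux errors by entropy
dissipation is a familiar device for finite volume methods \cite{CCL}. The new
points are the auxiliary viscosity and a decomposition of an arbitrary monotone
method (Lemma~\ref{lem:split}) whose remainder this viscosity controls.

The lower bound has a geometric explanation. A monotone method may contain a
term such as $h^\alpha\partial_{x_2}(\abs{\partial_{x_2}u}^\alpha
\partial_{x_2}u)$, of the kind introduced by von Neumann and Richtmyer
\cite{vNR}. For $\alpha=2$ it is of second order on smooth solutions. At a
shock, however, it creates a layer of thickness $\eta=h^{\alpha/(1+\alpha)}$,
and this layer acts on the shock front like a surface tension. In unit time it
flattens corrugations of height and wavelength $\sqrt\eta=h^\gamma$, which the
exact solution preserves.

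The paper is organized as follows. Section~\ref{sec:entropy} recalls what we
need about entropy solutions. Section~\ref{sec:method} defines the methods and
states the results. In Section~\ref{sec:regularized} we decompose the discrete
operator and introduce the artificial viscosity. The error estimate is proved in
Section~\ref{sec:upper}, and its optimality in Section~\ref{sec:lower}.
Appendix~\ref{app} contains the basic properties of monotone methods and treats
time discretization.

\section{Entropy solutions and viscous approximations}\label{sec:entropy}

We write $\norm{\cdot}_p$ for the norm in $L^p(\R^d)$. For $\psi\in C(\R)$, let
$\zeta^\psi(u)=\int_0^u\psi(\xi)\sqrt{a(\xi)}\,d\xi$. We use the notion of
solution from \cite{ChenPerthame}; see \cite{AEJ} for a recent account.

\begin{definition}
An \emph{entropy solution} of \eqref{eq:CD} is a function $u$ such that:
\begin{itemize}
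\item[(D.1)] $u\in L^\infty(\Pi_T)\cap C([0,T];L^1(\R^d))$ and $u(0)=u_0$.
\item[(D.2)] $Z_j:=\sum_i\partial_{x_i}\zeta^1_{ij}(u)\in L^2(\Pi_T)$, and
$\sum_i\partial_{x_i}\zeta^\psi_{ij}(u)=\psi(u)Z_j$ for all $\psi\in C(\R)$.
\item[(D.3)] For every convex $S\in C^2(\R)$, with $q'=S'f'$ and $R'=S'a$,
\[
  \partial_tS(u)+\nabla\cdot q(u)
  -\sum_{i,j}\partial_{x_i}\partial_{x_j}R_{ij}(u)\le-S''(u)\abs{Z}^2
  \quad\text{in }\mathcal D'(\Pi_T).
\]
\end{itemize}
\end{definition}

\begin{lemma}[\cite{ChenPerthame,ChenKarlsen}]\label{lem:PDE}
Let $u_0\in L^1(\R^d)\cap L^\infty(\R^d)\cap BV(\R^d)$. Then \eqref{eq:CD} has a
unique entropy solution $u$, and $\norm{u(t)}_1$, $\norm{u(t)}_\infty$,
$\abs{u(t)}_{BV}$ are bounded by their initial values. Let $\hu$ be the entropy
solution with the same $f$ and $u_0$, and with $a$ replaced by another
continuous, symmetric, nonnegative matrix $\ha$. Then
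\begin{equation}\label{eq:contdep}
  \norm{u(t)-\hu(t)}_1\le C\sup_\xi\bigl|\sqrt{a(\xi)}-\sqrt{\ha(\xi)}\bigr|
  \le C\sup_\xi\abs{a(\xi)-\ha(\xi)}^{1/2},
\end{equation}
where $C$ depends only on $d$, $T$ and the above norms of $u_0$.
\end{lemma}

If $\ha$ is uniformly positive definite, then $\hu$ is the usual energy
solution. That is, $\hu\in L^2(0,T;H^1)$, $\partial_t\hu\in L^2(0,T;H^{-1})$,
and the equation holds in $H^{-1}$ for almost every $t$. Only this qualitative
regularity will be used.

\section{Difference methods and main results}\label{sec:method}

Let $0<h\le1$. The grid cells are the cubes $hj+[-h/2,h/2)^d$, $j\in\Z^d$, and
$\pi_h$ denotes the projection by cell averages. Put
$D^i_\pm v=\pm(v(\cdot\pm he_i)-v)/h$. Fix an integer $m\ge1$ and the stencil
\[
  K=\{k\in\Z^d:\abs{k}_\infty\le m\},\qquad K_*=K\setminus\{0\}.
\]
For a function $g$ on $\R^K$, $\partial_kg$ is the derivative with respect to
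the variable with index $k$. For a function $v$ on $\R^d$ we write
\[
  g[v](x)=g\bigl((v(x+hk))_{k\in K}\bigr).
\]
The vector in $\R^K$ with all entries equal to one is denoted by $\one$. For
$0<\alpha\le1$, let $\norm{g}_{C^\alpha}$ be the supremum norm plus the H\"older
(for $\alpha=1$, Lipschitz) seminorm. For $1<\alpha\le2$, let
$\norm g_{C^\alpha}=\sup\abs g+\norm{\nabla g}_{C^{\alpha-1}}$.

Let $F^i,P^i:\R^K\to\R$, $1\le i\le d$, be functions that do not depend on the
variables whose index satisfies $k_i=-m$. They may depend on $h$. Then
\[
  \cL[v]=\sum_{i=1}^dD^i_-\Bigl(\frac1hP^i[v]-F^i[v]\Bigr)
\]
depends, at the point $x$, only on the values $v(x+hk)$, $k\in K$. The numerical
solution is the piecewise constant function $u_h$ defined by
\begin{equation}\label{eq:scheme}
  \partial_tu_h=\cL[u_h],\qquad u_h(0)=\pi_hu_0 .
\end{equation}

\begin{definition}\label{def:method}
Let $0<\alpha\le2$. We call \eqref{eq:scheme} a \emph{monotone method of class
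$\alpha$} for \eqref{eq:CD} if the following conditions hold.
\begin{itemize}
\item[(A.1)] \emph{Consistency.} For all $\xi\in\R$ and all $i,j$, we have
$F^i(\xi\one)=f^i(\xi)$, $P^i(\xi\one)=0$, and
\[
  \frac12\sum_{k\in K}\bigl(k_j\partial_kP^i+k_i\partial_kP^j\bigr)(\xi\one)
  =a_{ij}(\xi).
\]
\item[(A.2)] \emph{Monotonicity.} $\cL[v](x)$ is a nondecreasing function of
$v(x+hk)$ for each $k\in K_*$.
\item[(A.3)] \emph{Regularity.} There is a constant $L$, independent of $h$,
such that
\[
  \operatorname{Lip}(F^i)+\norm{\nabla P^i}_{C^\alpha}
  +\norm{f'}_{C^{\alpha/2}}\le L .
\]
\end{itemize}
\end{definition}

\begin{remark}\label{rem:local}
It suffices that these conditions hold for arguments in a neighbourhood of
$[-\norm{u_0}_\infty,\norm{u_0}_\infty]$. Indeed, we can compose each argument of
the fluxes with a smooth nondecreasing truncation that is the identity on this
interval. By the maximum principle, this changes neither $u$ nor $u_h$.
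\end{remark}

Problem \eqref{eq:scheme} is well posed by Lemma~\ref{lem:app}. Our first result
is the error estimate.

\begin{theorem}\label{thm:upper}
Let $d\ge1$, $0<\alpha\le2$ and
$u_0\in L^1(\R^d)\cap L^\infty(\R^d)\cap BV(\R^d)$. Let $u$ be the entropy
solution of \eqref{eq:CD}, and let $u_h$ be generated by a monotone method of
class $\alpha$. Then, for every measurable set $\Omega\subset\R^d$ of finite
measure,
\[
  \norm{u_h(t)-u(t)}_{L^1(\Omega)}
  \le C\,(1+\abs\Omega)\,h^{\frac{\alpha}{2+2\alpha}},\qquad t\in[0,T].
\]
The constant $C$ depends only on $d$, $m$, $\alpha$, $L$, $T$ and a bound for
$\norm{u_0}_1+\norm{u_0}_\infty+\abs{u_0}_{BV}$.
\end{theorem}

\begin{corollary}\label{cor:time}
Let $\tau\le Lh^2$ and $v^0=\pi_hu_0$. The same estimate holds for
$v^n-u(n\tau)$, $n\tau\le T$, if $v^n$ is given by the implicit method
$v^{n+1}=v^n+\tau\cL[v^{n+1}]$. It also holds for the explicit method
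$v^{n+1}=v^n+\tau\cL[v^n]$, provided that $\mathrm{Id}+\tau\cL$ preserves order
on functions bounded by $\norm{u_0}_\infty$.
\end{corollary}

To state the lower bound, let $d\ge2$, $a=0$, and $f=(f^1,0,\dots,0)$ with
$f^1(u)=(u^2-1)/2$. Let $F^1(p,q)$ be a locally Lipschitz flux, nondecreasing in
$p$ and nonincreasing in $q$, with $F^1(p,p)=f^1(p)$. The Godunov and
Engquist--Osher fluxes are examples. Consider
\begin{equation}\label{eq:bad}
  \partial_tu_h+D^1_-F^1\bigl(u_h,u_h(\cdot+he_1)\bigr)
  =h^\alpha D^2_-\bigl(\abs{D^2_+u_h}^\alpha D^2_+u_h\bigr),
\end{equation}
where the superscripts on $D_\pm$ indicate coordinate directions. This is
\eqref{eq:scheme} with $P^2=\abs s^\alpha s$, where $s$ is the difference of the
variables with indices $e_2$ and $0$. In view of Remark~\ref{rem:local}, it is a
monotone method of class $\alpha$. For $\alpha=2$ the flux $P^2=s^3$ is
\eqref{eq:averaged} with $a=0$ and $\lambda=1$.

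\begin{theorem}\label{thm:lower}
Let $d\ge2$, $0<\alpha\le2$, $\gamma=\alpha/(2+2\alpha)$ and $\Omega=(-1,1)^d$.
For the method \eqref{eq:bad}, put
\[
  \mathcal E_h(u_0)=\sup_{0\le t\le1}\norm{u_h(t)-u(t)}_{L^1(\Omega)} .
\]
There is a bounded subset $\mathcal U$ of
$L^1(\R^d)\cap L^\infty(\R^d)\cap BV(\R^d)$ with the following properties.
\begin{itemize}
\item[(i)] There is $c>0$ such that
$\sup_{u_0\in\mathcal U}\mathcal E_h(u_0)\ge ch^\gamma$ for all small $h$.
\item[(ii)] For every positive function $\varepsilon(h)$ that tends to zero as
$h\to0$, there is a single $u_0\in\mathcal U$ such that
\[
  \limsup_{h\to0}\frac{\mathcal E_h(u_0)}{\varepsilon(h)h^\gamma}=\infty .
\]
\end{itemize}
\end{theorem}

The data in $\mathcal U$ take values in $[-1,1]$. Hence the theorem remains true
if we add a diffusion term $\Delta A(u)$ with $A$ constant on $[-1,1]$,
discretized as in \eqref{eq:standard}.

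\section{Decomposition and regularization of the method}\label{sec:regularized}

In this section and the next, the hypotheses of Theorem~\ref{thm:upper} are in
force. The letters $C$ and $c$, and the symbol $\cO$, refer to positive
constants with the dependence stated there. We may assume that $h$ is small,
since $u$ and $u_h$ are bounded in $L^1$. We use the parameters
\begin{equation}\label{eq:param}
  \delta=h^{1/(1+\alpha)},\qquad\eta=\delta^\alpha,\qquad r=\sqrt\eta .
\end{equation}
Thus $r=h^\gamma$ and, because $\alpha\le2$,
\begin{equation}\label{eq:param2}
  h=\delta\eta,\qquad\delta\le r,\qquad h\le r^3 .
\end{equation}
Sums over $k$ or $l$ run over $K_*$ unless another range is shown. For a
function $z$ on $\R^d$ we write $z_k=z(\cdot+hk)$ and $\Delta_k=z_k-z$.

\subsection{Decomposition of the discrete operator}
Define $G:\R^K\to\R$ by
\[
  G[v](x)=\sum_{i=1}^d\bigl(P^i[v](x)-P^i[v](x-he_i)\bigr),
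\]
so that $\cL[v]=h^{-2}G[v]-\sum_iD^i_-F^i[v]$. By (A.2) and (A.3),
\begin{equation}\label{eq:almostmono}
  \partial_kG\ge-Ch\quad\text{on }\R^K,\qquad k\in K_* .
\end{equation}
With the convention $\partial_lP^i=0$ for $l\notin K$, we have
\[
  (\partial_kG)[v](x)=\sum_{i=1}^d
  \bigl((\partial_kP^i)[v](x)-(\partial_{k+e_i}P^i)[v](x-he_i)\bigr).
\]
Consequently, for every function $v$,
\begin{equation}\label{eq:conserv}
  \sum_{k\in K}(\partial_kG)[v](x-hk)=0 .
\end{equation}
Let $w_k(\xi)=\partial_kG(\xi\one)$. For every function $g$ on $\Z^d$,
\[
  \sum_{k\in K}w_k(\xi)g(k)
  =\sum_{i=1}^d\sum_{k\in K}\partial_kP^i(\xi\one)\bigl(g(k)-g(k-e_i)\bigr).
\]
Take $g=1$, $g=k_j$ and $g=k_jk_{j'}$. Using (A.1), and in particular
$\sum_{k\in K}\partial_kP^i(\xi\one)=0$, we find
\begin{equation}\label{eq:moments}
  \sum_{k\in K}w_k=0,\qquad\sum_kw_k\,k=0,\qquad
  \frac12\sum_kw_k\,k\otimes k=a .
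\end{equation}

Put $b_k=(f^i)'$ if $k=-e_i$ for some $i$, and $b_k=0$ otherwise. For
$k\in K_*$ define
\[
  \mu_k=w_k+hb_k+C_0\eta,\qquad\sigma_k=\sqrt{\mu_k},\qquad
  \ha=\frac12\sum_k\mu_k\,k\otimes k .
\]
By \eqref{eq:almostmono} and $h\le\eta$, we can fix $C_0$ such that
$\eta\le\mu_k\le C$. From \eqref{eq:moments},
\begin{equation}\label{eq:mumoments}
  \sum_k\mu_k\,k=-hf',\qquad\abs{\ha-a}\le C\eta,\qquad
  \ha\ge\eta\,\mathrm{Id}.
\end{equation}

For $k,l\in K$, let $c_{kl}(\xi)=\partial_k\partial_lG(\xi\one)$ if $\alpha>1$,
and $c_{kl}=0$ if $\alpha\le1$. In both cases $c_{kl}=c_{lk}$, and (A.3) gives
\begin{equation}\label{eq:taylor}
  \Bigl|\partial_kG(\xi\one+y)-w_k(\xi)-\sum_{l\in K}c_{kl}(\xi)y_l\Bigr|
  \le C\abs y^\alpha,\qquad y\in\R^K .
\end{equation}
Monotonicity forces $c_{kl}$ to be small where $\mu_k$ is small. This is a
version of Glaeser's inequality \cite{Glaeser}.

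\begin{lemma}\label{lem:glaeser}
Let $k\in K_*$, $l\in K$ and $\xi,\xi'\in\R$. Then:
\begin{itemize}
\item[(i)] $\abs{c_{kl}(\xi)}\le C\delta^{-1}\sqrt{\eta\mu_k(\xi)}$.
\item[(ii)] $\abs{\sigma_k(\xi')-\sigma_k(\xi)}
\le Cr\,(1+\abs{\xi'-\xi}/\delta)^2$.
\item[(iii)] If $\abs{\xi'-\xi}\le2\delta$, then
$\abs{\mu_k(\xi')-\mu_k(\xi)}\le C(\eta+\mu_k(\xi)\abs{\xi'-\xi}/\delta)$, and
$c\mu_k(\xi)\le\mu_k(\xi')\le C\mu_k(\xi)$.
\end{itemize}
\end{lemma}

\begin{proof}
Use \eqref{eq:taylor} with $y_l=\pm s$ and all other entries zero. Together with
\eqref{eq:almostmono}, this gives
\[
  s\abs{c_{kl}(\xi)}\le w_k(\xi)+Ch+Cs^\alpha\le C(\mu_k(\xi)+s^\alpha),
  \qquad s>0 .
\]
For $s=\delta\sqrt{\mu_k/\eta}$ we have
$s^\alpha=\eta(\mu_k/\eta)^{\alpha/2}\le\mu_k$, and (i) follows.

Next take $y=(\xi'-\xi)\one$ in \eqref{eq:taylor}. With
$\rho=\abs{\xi'-\xi}/\delta$, part (i) and $\abs{hb_k}\le C\eta$ yield
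\[
  \abs{\mu_k(\xi')-\mu_k(\xi)}
  \le C\rho\sqrt{\eta\mu_k(\xi)}+C\eta(1+\rho)^2 .
\]
Dividing by $\sigma_k(\xi')+\sigma_k(\xi)\ge\sigma_k(\xi)\ge r$ gives (ii). The
first claim of (iii) follows because $\eta\le\mu_k$. It implies
$\mu_k(\xi')\le C\mu_k(\xi)$, and the reverse bound follows by symmetry.
\end{proof}

We now write $\cL$ as a split operator with the positive weights $\mu_k$, plus
the discrete divergence of a small flux.

\begin{lemma}\label{lem:split}
Let $z$ be a bounded function such that $\abs{\Delta_k}\le2\delta$ everywhere,
for all $k\in K_*$. Then
\begin{equation}\label{eq:split}
  h^2\cL[z]=\sum_k\int_z^{z_k}\mu_k(\xi)\,d\xi
  +\sum_k\bigl(E_k-E_k(\cdot-hk)\bigr),
\end{equation}
where
\begin{equation}\label{eq:Ebound}
  \abs{E_k}\le C\sum_l\Bigl(\eta\abs{\Delta_l}
  +\frac{\sqrt{\eta\mu_l(z)}}{\delta}\,\Delta_l^2\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
For $k\in K$, put
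\[
  \epsilon_k(x,s)=(\partial_kG)[\min(z,s)](x)-w_k(s),\qquad
  \tilde E_k(x)=\int_{-\infty}^{z_k(x)}\epsilon_k(x,s)\,ds .
\]
The integrand vanishes for $s\le\min_{l\in K}z_l(x)$. The function
$s\mapsto G[\min(z,s)](x)$ increases or decreases from $0$ to $G[z](x)$, not
necessarily monotonically, and its derivative is the sum of
$(\partial_kG)[\min(z,s)](x)$ over those $k\in K$ with $z_k(x)>s$. Since
$\sum_{k\in K}w_k=0$, integration in $s$ gives
\[
  G[z]=\sum_k\int_z^{z_k}w_k(s)\,ds+\sum_{k\in K}\tilde E_k .
\]
By \eqref{eq:conserv} and \eqref{eq:moments},
\[
  \sum_{k\in K}\tilde E_k(x-hk)
  =\int_{-\infty}^{z(x)}\sum_{k\in K}\epsilon_k(x-hk,s)\,ds=0 .
\]
Hence $\sum_{k\in K}\tilde E_k=\sum_k(\tilde E_k-\tilde E_k(\cdot-hk))$, because
the term $k=0$ cancels.

Let $k\in K_*$ and $\min_{l\in K}z_l\le s\le z_k$. Then $\abs{s-z}\le2\delta$,
and \eqref{eq:taylor} gives
\[
  \abs{\epsilon_k}\le C\eta+\sum_{l\in K}\abs{c_{kl}(s)}\,(s-z_l)^+ .
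\]
Taking the supremum over this range of $s$, we obtain
\[
  |\tilde E_k|\le C\eta\sum_l\abs{\Delta_l}
  +\sum_{l\in K}\sup_s\abs{c_{kl}(s)}\,(\Delta_k^2+\Delta_l^2),
\]
where $\Delta_0=0$. By Lemma~\ref{lem:glaeser}(i) and (iii),
$\abs{c_{kl}(s)}\le C\delta^{-1}\sqrt{\eta\mu_k(z)}$. We use this bound for the
term with $\Delta_k^2$. For the term with $\Delta_l^2$, $l\ne0$, we use the same
bound with $k$ and $l$ interchanged, which is valid since $c_{kl}=c_{lk}$. Thus
$\tilde E_k$ satisfies \eqref{eq:Ebound}.

For the convective part, write $F^i[z]=f^i(z)+\varphi^i$, where
$\abs{\varphi^i}\le C\sum_l\abs{\Delta_l}$. Then
\[
  -h^2D^i_-F^i[z]=\int_z^{z_{-e_i}}hb_{-e_i}(\xi)\,d\xi
  -h\bigl(\varphi^i-\varphi^i(\cdot-he_i)\bigr).
\]
Finally, $\sum_k\Delta_k=\frac12\sum_k(\Delta_k-\Delta_k(\cdot-hk))$. So
\eqref{eq:split} holds with $E_k=\tilde E_k-\frac12C_0\eta\Delta_k$, to which we
add $-h\varphi^i$ when $k=e_i$. Since $h\le\eta$, the added terms also satisfy
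\eqref{eq:Ebound}.
\end{proof}

\subsection{The regularized method}
Let $\omega\in C_c^\infty(\R^d)$ be a nonnegative, even mollifier, and put
$\omega_r=r^{-d}\omega(\cdot/r)$. For $M,N\ge1$ and $k\in K_*$, define
\[
  \Phi_k(p,q)=M\eta\,(q-p)+\frac M\delta\abs{q-p}\int_p^q\mu_k(\xi)\,d\xi
  +N\sign(q-p)\bigl(\abs{q-p}-\delta\bigr)^+ .
\]
This function is locally Lipschitz, nondecreasing in $q$, nonincreasing in $p$,
and has the sign of $q-p$. We abbreviate $\Phi_k=\Phi_k(z,z_k)$ and set
\[
  \cV[z]=\frac1{h^2}\sum_k\bigl(\Phi_k-\Phi_k(\cdot-hk)\bigr).
\]
From now on $z$ is the solution of the regularized method
\begin{equation}\label{eq:aux}
  \partial_tz=\cL[z]+\cV[z],\qquad z(0)=z^0:=\pi_h(u_0\star\omega_r).
\end{equation}
This method is monotone and conservative, so Lemma~\ref{lem:app} applies. Hence
$z(t)$ is piecewise constant, and it is bounded in $L^1\cap L^\infty\cap BV$
independently of $h$, $M$ and $N$. Moreover,
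\begin{equation}\label{eq:z0}
  \norm{z^0-u_0}_1\le Cr,\qquad
  \norm{z^0(\cdot+hk)-z^0}_\infty\le C\frac hr=Cr\delta\le\delta
\end{equation}
for small $h$.

\begin{lemma}\label{lem:barrier}
Given $h$ and $M$, we can choose $N$ such that $\abs{\Delta_k}\le2\delta$
everywhere, for all $t\ge0$ and $k\in K_*$.
\end{lemma}

\begin{proof}
By \eqref{eq:z0}, $\partial_tz(0)$ does not depend on $N$. By
Lemma~\ref{lem:app}, $\norm{\partial_tz(t)}_1\le\norm{\partial_tz(0)}_1$. Also
$\norm{\cL[z]}_1\le Ch^{-2}\norm z_1$. Therefore $\norm{\cV[z(t)]}_1$ is bounded
independently of $t$ and $N$, and so is
\[
  \sum_k\int\Phi_k\Delta_k\,dx=-h^2\int z\,\cV[z]\,dx .
\]
If $\abs{\Delta_k}>2\delta$ on some cell, the left-hand side is at least
$2N\delta^2h^d$. This is impossible for large $N$.
\end{proof}

We always choose $N$ in this way. Then Lemma~\ref{lem:split} applies to $z$, and
\begin{equation}\label{eq:zeq}
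  h^2\partial_tz=\sum_k\int_z^{z_k}\mu_k\,d\xi
  +\sum_k\bigl((E_k+\Phi_k)-(E_k+\Phi_k)(\cdot-hk)\bigr).
\end{equation}
Introduce
\[
  \theta_k=\eta+\mu_k(z)\frac{\abs{\Delta_k}}\delta,\qquad
  Q=\sum_k\theta_k\Delta_k^2 .
\]
By \eqref{eq:Ebound}, Young's inequality and $\abs{\Delta_k}\le2\delta$, and by
Lemma~\ref{lem:glaeser}(iii),
\begin{equation}\label{eq:dominate}
  \sum_k\abs{E_k\Delta_k}
  \le C\sum_k\Bigl(\eta\Delta_k^2+\mu_k(z)\frac{\Delta_k^4}{\delta^2}\Bigr)
  \le CQ,\qquad
  \sum_k\Phi_k\Delta_k\ge cMQ .
\end{equation}
The constants here do not depend on $M$ or $N$. The proofs of
Lemmas~\ref{lem:flux} and~\ref{lem:diss} each require $M$ to exceed a constant
that is independent of $M$, $N$ and $h$. We fix $M$ accordingly. Other constants
may then depend on $M$, but none depends on $N$.

\begin{lemma}\label{lem:flux}
We have
\[
  \sum_k\iint_{\Pi_T}\bigl(\abs{E_k}+\abs{\Phi_k}\bigr)\,dx\,dt\le C\eta h .
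\]
\end{lemma}

\begin{proof}
Multiply \eqref{eq:zeq} by $z$ and integrate. The function
$\int_z^{z_k}\xi\mu_k(\xi)\,d\xi$ is the difference of two translates of an
integrable function, so its integral over $\R^d$ is zero. Hence
\[
  \frac{h^2}2\frac d{dt}\norm z_2^2
  =-\sum_k\int\Bigl(\int_z^{z_k}\mu_k(\xi)(\xi-z)\,d\xi
  +(E_k+\Phi_k)\Delta_k\Bigr)dx .
\]
For large $M$, \eqref{eq:dominate} gives
$\sum_k\abs{E_k\Delta_k}\le\frac12\sum_k\Phi_k\Delta_k$. Using
Lemma~\ref{lem:glaeser}(iii), we conclude that
\begin{equation}\label{eq:energy}
  \sum_k\iint_{\Pi_T}\bigl(\mu_k(z)\Delta_k^2+\Phi_k\Delta_k\bigr)\,dx\,dt
  \le Ch^2 .
\end{equation}
The penalty term in $\Phi_k$ vanishes unless $\abs{\Delta_k}>\delta$. Together
with \eqref{eq:Ebound} and $\eta\le\mu_l$, this shows that
\[
  \abs{E_k}+\abs{\Phi_k}\le C\eta\sum_l\abs{\Delta_l}
  +\frac C\delta\sum_l\bigl(\mu_l(z)\Delta_l^2+\Phi_l\Delta_l\bigr).
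\]
The $BV$ bound gives $\norm{\Delta_l}_1\le Ch$. By \eqref{eq:energy}, the
integral in the lemma is at most $C\eta h+Ch^2/\delta=C\eta h$.
\end{proof}

We shall twice use the following summation by parts. If $B(x,\xi)$ is bounded
and $Y\in L^1(\R^d)$, then
\begin{equation}\label{eq:sbp}
\begin{split}
  \int B(x,z)\bigl(Y-Y(\cdot-hk)\bigr)\,dx
  =&-\int Y\,\bigl(B(x,z_k)-B(x,z)\bigr)\,dx\\
   &-\int Y\,\bigl(B(x+hk,z_k)-B(x,z_k)\bigr)\,dx .
\end{split}
\end{equation}

\begin{lemma}\label{lem:zuh}
For $0\le t\le T$, we have $\norm{z(t)-u_h(t)}_1\le Cr$.
\end{lemma}

\begin{proof}
Put
\begin{align*}
  \Lambda_0(t)&=\iint\omega_r(x-y)\abs{z(t,x)-u_h(t,y)}\,dx\,dy,\\
  B_0(x,\xi)&=\int\omega_r(x-y)\sign\bigl(\xi-u_h(t,y)\bigr)\,dy .
\end{align*}
Every translate of $u_h$ solves $\partial_tv=\cL[v]$. Apply
Lemma~\ref{lem:app}(i), with $\cM=\cL$, to $z$ and each of these translates, and
average with the weight $\omega_r$. For almost every $t$ this gives
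\[
  \Lambda_0'\le\int B_0(x,z)\,\cV[z]\,dx .
\]
The function $B_0$ is nondecreasing in $\xi$, and $\abs{\nabla_xB_0}\le C/r$. So
in \eqref{eq:sbp} with $Y=\Phi_k$, the first term on the right is nonpositive
and the second is at most $C(h/r)\norm{\Phi_k}_1$. By Lemma~\ref{lem:flux},
$\Lambda_0(t)\le\Lambda_0(0)+C\eta/r$. Since $u_h$ is bounded in $BV$, we have
$\abs{\Lambda_0-\norm{z-u_h}_1}\le Cr$. The claim follows from \eqref{eq:z0}.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

Let $\hu$ be the solution of the uniformly parabolic problem
\begin{equation}\label{eq:visc}
  \partial_t\hu+\nabla\cdot f(\hu)=\nabla\cdot\bigl(\ha(\hu)\nabla\hu\bigr),
  \qquad\hu(0)=u_0 .
\end{equation}
By Lemma~\ref{lem:PDE} and \eqref{eq:mumoments},
\begin{equation}\label{eq:uhat}
  \norm{\hu(t)-u(t)}_1\le Cr,\qquad\norm{\nabla\hu(t)}_1\le C .
\end{equation}
It remains to compare $z$ with $\hu$. Put
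\[
  \beta(s)=\delta\log\cosh(s/\delta),\qquad
  \kappa(s)=\beta''(s)=\delta^{-1}\cosh^{-2}(s/\delta).
\]
Then
\begin{equation}\label{eq:beta}
  \abs s-\delta\le\beta(s)\le\abs s,\qquad\abs{\beta'}\le1,\qquad
  \abs{\kappa'}\le\frac{2\kappa}\delta,\qquad
  \int\kappa(s)\Bigl(1+\frac{\abs s}\delta\Bigr)^4ds\le C .
\end{equation}
The quantity we estimate is
\[
  \Lambda(t)=\iint\omega_r(x-y)\,\beta\bigl(z(t,x)-\hu(t,y)\bigr)\,dx\,dy .
\]

\subsection{Main error equation}
We suppress $t$. The functions $z$, $z_k$, $E_k$ and $\Phi_k$ are evaluated at
$x$, and $\hu$ is evaluated at $y$. As in the kinetic formulation
\cite{ChenPerthame,KRS2}, let $\chi=\chi(x,\xi)$ be $1$ if $0<\xi<z(x)$, $-1$ if
$z(x)<\xi<0$, and $0$ otherwise. For bounded $g=g(x,\xi)$, or for
$g\in L^1(\R^d\times\R)$,
\begin{equation}\label{eq:chi}
  \int\!\!\int_z^{z_k}g(x,\xi)\,d\xi\,dx
  =\iint\chi\,\bigl(g(x-hk,\xi)-g(x,\xi)\bigr)\,d\xi\,dx .
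\end{equation}
For $g=g(y,\xi)$, we write
\[
  \av g(x,\xi)=\int\omega_r(x-y)\,\kappa\bigl(\xi-\hu(y)\bigr)\,g(y,\xi)\,dy .
\]
Define
\begin{align*}
  B(x,\xi)&=\int\omega_r(x-y)\,\beta'\bigl(\xi-\hu(y)\bigr)\,dy,\\
  g_k&=\sigma_k(\hu)\,k\cdot\nabla\hu,\qquad J_k=\av{\sigma_k(\xi)g_k}.
\end{align*}
Note that $\nabla B=-\av{\nabla\hu}$, where $\nabla$ acts on $B$ in the variable
$x$. We also need the Taylor remainders
\begin{align*}
  R_k&=\frac{B(x-hk,\xi)-B(x,\xi)}{h^2}+\frac1h\,k\cdot\nabla B
  -\frac12(k\cdot\nabla)^2B,\\
  \tilde R_k&=\frac{J_k(x,\xi)-J_k(x-hk,\xi)}h-k\cdot\nabla J_k .
\end{align*}

\begin{lemma}\label{lem:erroreq}
The function $\Lambda$ is absolutely continuous, and for almost every $t$,
\[
  \Lambda'=\term_1+\term_2+\term_3+\term_4
  -\iint\omega_r(x-y)\,\cD(x,y)\,dx\,dy,
\]
where
\begin{align*}
  \term_1&=\iint\chi\av{\bigl(f'(\hu)-f'(\xi)\bigr)\cdot\nabla\hu}\,d\xi\,dx,\\
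  \term_2&=-\frac12\sum_k\iint\chi\;k\cdot\nabla
  \av{\bigl(\sigma_k(\xi)-\sigma_k(\hu)\bigr)^2\,k\cdot\nabla\hu}\,d\xi\,dx,\\
  \term_3&=\sum_k\iint\chi\,\bigl(\mu_k(\xi)R_k+\tilde R_k\bigr)\,d\xi\,dx,\\
  \term_4&=-\frac1{h^2}\sum_k\int(E_k+\Phi_k)
  \bigl(B(x+hk,z_k)-B(x,z_k)\bigr)\,dx,
\end{align*}
and
\begin{equation}\label{eq:D}
\begin{split}
  \cD=\sum_k\Bigl[&\,\frac12\kappa(z-\hu)\,g_k^2
  -\frac{g_k}h\int_z^{z_k}\sigma_k(\xi)\kappa(\xi-\hu)\,d\xi\\
  &+\frac1{h^2}\int_z^{z_k}\mu_k(\xi)\int_z^\xi\kappa(s-\hu)\,ds\,d\xi
  +\frac{E_k+\Phi_k}{h^2}\int_z^{z_k}\kappa(s-\hu)\,ds\Bigr].
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
The function $(t,y,s)\mapsto\int\omega_r(x-y)\beta(z(t,x)-s)\,dx$ is smooth in
$(y,s)$ and $C^1$ in $t$. The chain rule for energy solutions therefore shows
that $\Lambda$ is absolutely continuous, with $\Lambda'=X_1+X_2$, where
\[
  X_1=\int B(x,z)\,\partial_tz\,dx,\qquad
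  X_2=-(\partial_t\hu,\phi)_{H^{-1},H^1},
\]
and $\phi(y)=\int\omega_r(x-y)\beta'(z(x)-\hu(y))\,dx$.

By \eqref{eq:visc},
$X_2=\int(\phi\,f'(\hu)\cdot\nabla\hu+\nabla\phi\cdot\ha(\hu)\nabla\hu)\,dy$,
and
\[
  \nabla\phi=-\int(\nabla\omega_r)(x-y)\,\beta'(z-\hu)\,dx
  -\nabla\hu\int\omega_r(x-y)\,\kappa(z-\hu)\,dx .
\]
Insert $\beta'(z-\hu)=\beta'(-\hu)+\int\chi\,\kappa(\xi-\hu)\,d\xi$. The terms
with $\beta'(-\hu)$ vanish, because $\beta'(-\hu)f'(\hu)\cdot\nabla\hu$ is a
divergence and $\int\nabla\omega_r=0$. Since
$\ha(\hu)\nabla\hu\cdot\nabla\hu=\frac12\sum_kg_k^2$, we get
\begin{equation}\label{eq:X2}
\begin{split}
  X_2={}&\iint\chi\Bigl(\av{f'(\hu)\cdot\nabla\hu}
  -\nabla\cdot\av{\ha(\hu)\nabla\hu}\Bigr)\,d\xi\,dx\\
  &-\frac12\sum_k\iint\omega_r(x-y)\,\kappa(z-\hu)\,g_k^2\,dx\,dy .
\end{split}
\end{equation}
The last line accounts for the first term in \eqref{eq:D}.

In $X_1$ we insert \eqref{eq:zeq}. By \eqref{eq:sbp}, the fluxes $E_k+\Phi_k$
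produce $\term_4$ and the fourth term in \eqref{eq:D}. In the remaining part we
write, under the $\xi$-integral,
\[
  B(x,z)=B(x,\xi)-\bigl(B(x,\xi)-B(x,z)\bigr).
\]
The difference in parentheses produces the third term in \eqref{eq:D}. By
\eqref{eq:chi} and \eqref{eq:mumoments}, what is left of $X_1$ is
\begin{equation}\label{eq:X1}
\begin{split}
  \frac1{h^2}&\sum_k\iint\chi\,\mu_k(\xi)
  \bigl(B(x-hk,\xi)-B(x,\xi)\bigr)\,d\xi\,dx\\
  &=\iint\chi\Bigl(-\av{f'(\xi)\cdot\nabla\hu}
  -\nabla\cdot\av{\ha(\xi)\nabla\hu}+\sum_k\mu_k(\xi)R_k\Bigr)\,d\xi\,dx .
\end{split}
\end{equation}

The convective terms in \eqref{eq:X2} and \eqref{eq:X1} add up to $\term_1$. For
the second order terms we use
\[
  \ha(\xi)+\ha(\hu)=\sum_k\Bigl(\sigma_k(\xi)\sigma_k(\hu)
  +\frac12\bigl(\sigma_k(\xi)-\sigma_k(\hu)\bigr)^2\Bigr)k\otimes k .
\]
Their sum is thus $\term_2-\sum_k\iint\chi\,k\cdot\nabla J_k\,d\xi\,dx$. Finally,
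by \eqref{eq:chi},
\[
  -\iint\chi\,k\cdot\nabla J_k\,d\xi\,dx
  =\iint\chi\,\tilde R_k\,d\xi\,dx+\frac1h\int\!\!\int_z^{z_k}J_k\,d\xi\,dx .
\]
This completes $\term_3$ and produces the second term in \eqref{eq:D}.
\end{proof}

\subsection{Dissipative term}
The function $\cD$ is the discrete counterpart of the square in
\eqref{eq:square}. The artificial viscosity restores its sign.

\begin{lemma}\label{lem:diss}
If $M$ is large enough, then $\cD\ge0$ pointwise.
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $M$ or $N$. Put
$\kappa_0=\kappa(z-\hu)>0$, and let $s$ and $\xi$ lie between $z$ and $z_k$.
Since $\abs{\Delta_k}\le2\delta$, \eqref{eq:beta} and
Lemma~\ref{lem:glaeser}(iii) give
\[
  e^{-4}\le\frac{\kappa(s-\hu)}{\kappa_0}\le e^4,\qquad
  \frac{\kappa(s-\hu)}{\kappa_0}
  =1+\cO\Bigl(\frac{\abs{\Delta_k}}\delta\Bigr),\qquad
  \mu_k(\xi)=\mu_k(z)+\cO(\theta_k).
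\]
As $\mu_k(z)\abs{\Delta_k}/\delta\le\theta_k$, it follows that
\[
  \mu_k(\xi)\Bigl(\frac{\kappa(s-\hu)}{\kappa_0}\Bigr)^j
  =\mu_k(z)+\cO(\theta_k),\qquad j=1,2 .
\]
Minimizing over $g_k$, we see that the first two terms in the bracket in
\eqref{eq:D} add up to at least
\[
  -\frac1{2h^2\kappa_0}
  \Bigl(\int_z^{z_k}\sigma_k(\xi)\kappa(\xi-\hu)\,d\xi\Bigr)^2
  \ge-\frac{\kappa_0}{2h^2}\,\Delta_k^2\bigl(\mu_k(z)+C\theta_k\bigr).
\]
The third term is at least
\[
  \frac{\kappa_0}{2h^2}\,\Delta_k^2\bigl(\mu_k(z)-C\theta_k\bigr).
\]
The leading parts cancel. By \eqref{eq:dominate}, the sum over $k$ of the fourth
terms is at least
\[
  \frac{\kappa_0}{h^2}\sum_k
  \bigl(e^{-4}\Phi_k\Delta_k-e^4\abs{E_k\Delta_k}\bigr)
  \ge\frac{\kappa_0}{h^2}(cM-C)Q .
\]
Altogether $\cD\ge h^{-2}\kappa_0(cM-C)Q$, which is nonnegative for large $M$.
\end{proof}

\subsection{Bounding error terms}
Suppose that $\abs{g(y,\xi)}\le(1+\abs{\xi-\hu(y)}/\delta)^4\abs{\nabla\hu(y)}$.
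Placing the derivatives on $\omega_r$ and using \eqref{eq:beta} and
\eqref{eq:uhat}, we obtain
\begin{equation}\label{eq:avbound}
  \iint\abs{\nabla^j\av g}\,d\xi\,dx\le Cr^{-j},\qquad j=0,1,2 .
\end{equation}

\begin{estimate}\label{est:1}
We have $\abs{\term_1}+\abs{\term_2}\le Cr$.
\end{estimate}

\begin{proof}
By (A.3) and $\delta^{\alpha/2}=r$,
\[
  \abs{f'(\hu)-f'(\xi)}\le Cr\,(1+\abs{\xi-\hu}/\delta).
\]
So \eqref{eq:avbound} with $j=0$ gives $\abs{\term_1}\le Cr$. By
Lemma~\ref{lem:glaeser}(ii) and \eqref{eq:avbound} with $j=1$, we have
$\abs{\term_2}\le Cr^2\cdot r^{-1}$.
\end{proof}

\begin{estimate}\label{est:2}
We have $\abs{\term_3}\le Cr$.
\end{estimate}

\begin{proof}
By Taylor's formula with integral remainder,
\[
  \iint\bigl(\abs{R_k}+|\tilde R_k|\bigr)\,d\xi\,dx
  \le Ch\iint\bigl(\abs{\nabla^3B}+\abs{\nabla^2J_k}\bigr)\,d\xi\,dx .
\]
Recall that $\nabla B=-\av{\nabla\hu}$. By \eqref{eq:avbound} with $j=2$, the
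right-hand side is at most $Ch/r^2$. This is at most $Cr$ by \eqref{eq:param2}.
\end{proof}

\begin{estimate}\label{est:3}
We have $\int_0^T\abs{\term_4}\,dt\le Cr$.
\end{estimate}

\begin{proof}
Since $\abs{\beta'}\le1$, we have $\abs{\nabla B}\le C/r$. By
Lemma~\ref{lem:flux}, the integral is at most
$Ch^{-2}\cdot(h/r)\cdot\eta h=Cr$.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{thm:upper}}
By \eqref{eq:beta}, \eqref{eq:z0} and the $BV$ bound on $u_0$, we have
$\Lambda(0)\le Cr$. Lemmas~\ref{lem:erroreq} and~\ref{lem:diss} and
Estimates~\ref{est:1}--\ref{est:3} then give $\Lambda(t)\le Cr$ on $[0,T]$. Since
$\beta\ge0$ and $\abs s\le\beta(s)+\delta$,
\[
  \norm{z(t)-\hu(t)}_{L^1(\Omega)}
  \le\Lambda(t)+\delta\abs\Omega+Cr\norm{\nabla\hu(t)}_1
  \le C(1+\abs\Omega)\,r .
\]
Combining this with Lemma~\ref{lem:zuh} and \eqref{eq:uhat}, and recalling that
$r=h^{\alpha/(2+2\alpha)}$, we obtain the theorem. \qed

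\begin{remark}
Convergence persists if $\nabla P^i$ and $f'$ are only bounded and uniformly
continuous, uniformly in $h$. Choose a concave modulus of continuity $\varpi$
with $\varpi(s)\ge s$, such that $\nabla P^i$ has modulus $\varpi$ and $f'$ has
modulus $\sqrt\varpi$. Replace \eqref{eq:param} by $\delta\varpi(\delta)=h$,
$\eta=\varpi(\delta)$ and $r=\sqrt\eta$. Then \eqref{eq:param2} holds for small
$h$, and $\varpi(s)\le\eta(1+s/\delta)$. The proof for $\alpha\le1$ uses nothing
more about the moduli, so the error is $\cO(\sqrt\eta)$. By
Theorem~\ref{thm:lower}, no positive rate holds throughout this class when
$d\ge2$.
\end{remark}

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

We keep the parameters \eqref{eq:param}. Let $\mathcal U$ be the set of
functions
\begin{equation}\label{eq:data}
  u_0(x)=
  \begin{cases}
    \sign\bigl(W(x_2)-x_1\bigr),
    &\abs{x_1}<2,\ 0<x_2<1,\ \abs{x_j}<1\ (j\ge3),\\
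    0,&\text{otherwise},
  \end{cases}
\end{equation}
where $W:(0,1)\to[-1,1]$ has total variation at most $6$. This set is bounded in
$L^1\cap L^\infty\cap BV$.

On each line parallel to the $x_1$-axis, the entropy solution solves Burgers'
equation. The jump from $1$ to $-1$ is a stationary admissible shock, and waves
travel at speed at most one. Hence
\begin{equation}\label{eq:stationary}
  u(t,x)=u_0(x)\qquad\text{for }\abs{x_1}<1,\ 0\le t\le1 .
\end{equation}
Let $\ell=\ell(h)$ be the smallest multiple of $h$ with $\ell\ge r$, so that
$\ell\le2r$. Define the square wave
\[
  W_\ell(s)=(-1)^{\lfloor s/\ell\rfloor}\ell .
\]
Its variation on an interval $I$ is at most $2\abs I+2\ell$.

\begin{lemma}\label{lem:local}
For every open interval $I\subset(0,1)$ there are $c_I,h_I>0$ with the following
property. If $h\le h_I$ and $u_0\in\mathcal U$ has $W=W_{\ell(h)}$ on $I$, then
$\mathcal E_h(u_0)\ge c_Ih^\gamma$.
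\end{lemma}

\begin{proof}
Here the constants may depend on $I$, $d$, $\alpha$ and $F^1$, but not on $h$ or
$W$. Write $v=u_h$, $\mathcal E=\mathcal E_h(u_0)$, and
$\partial^hg=g(\cdot+he_2)-g$. Let $V=I\times(-1,1)^{d-2}$, and fix open boxes
$V_0\Subset V_1\Subset V$. Put $\Sigma_j=(-\ell,\ell)\times V_j$. We may assume
that $\mathcal E\le\ell\abs{V_0}/2$, since otherwise there is nothing to prove.

\emph{Step 1: a priori bounds.} By Lemma~\ref{lem:app}, $\abs v\le1$ and
$\abs{v(t)}_{BV}\le C$. Multiply \eqref{eq:bad} by $v$, and apply
Lemma~\ref{lem:app}(i) to the convective part. This gives
\begin{equation}\label{eq:lowerenergy}
  \int_0^1\!\!\int|\partial^hv|^{2+\alpha}\,dx\,dt\le Ch^2 .
\end{equation}
Since $\abs s^{1+\alpha}\le\delta^\alpha\abs s+\delta^{-1}\abs s^{2+\alpha}$, we
also have
\begin{equation}\label{eq:lowerflux}
  \frac1h\int_0^1\!\!\int|\partial^hv|^{1+\alpha}\,dx\,dt
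  \le C\Bigl(\eta+\frac h\delta\Bigr)\le Cr^2 .
\end{equation}

\emph{Step 2: the shock layer is thick.} We show that the set
\[
  \mathcal Z=\bigl\{(t,x)\in(0,1)\times\Sigma_1:\abs{v(t,x)}\le3/4\bigr\}
\]
has measure at least $cr^2$. The argument is a discrete form of the
Modica--Mortola inequality \cite{Modica}.

Let $g(s)=\max(-\frac12,\min(s,\frac12))$. For small $h$, we have
$\Sigma_0+se_2\subset\Sigma_1$ for $0\le s\le\ell$. Almost everywhere in
$\Sigma_0$, $\abs{u_0}=1$ and $u_0(x+\ell e_2)=-u_0(x)$. By
\eqref{eq:stationary}, for each $t\le1$,
\[
  \ell\abs{V_0}\le2\ell\abs{V_0}-2\mathcal E
  \le\int_{\Sigma_0}\abs{g(v(t,x+\ell e_2))-g(v(t,x))}\,dx
  \le\frac\ell h\int_{\Sigma_1}|\partial^hg(v)|\,dx .
\]
For $0<\lambda\le1/4$, we have the pointwise bound
\[
  |\partial^hg(v)|\le\lambda\,1_{\{\abs v\le3/4\}}
  +\lambda^{-1-\alpha}|\partial^hv|^{2+\alpha}.
\]
Indeed, if $|\partial^hv|>\lambda$, the last term suffices. If
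$|\partial^hv|\le\lambda$, the left-hand side is at most $\lambda$, and it
vanishes when $\abs v>3/4$.

Take $\lambda=\Theta\delta$ and integrate over $(0,1)\times\Sigma_1$. By
\eqref{eq:lowerenergy} and $\delta^{1+\alpha}=h$,
\[
  h\abs{V_0}\le\Theta\delta\abs{\mathcal Z}+C\,\Theta^{-1-\alpha}h .
\]
Fix $\Theta$ so that the last term is at most $h\abs{V_0}/2$. For small $h$ we
then have $\lambda\le1/4$, and
\begin{equation}\label{eq:thick}
  \abs{\mathcal Z}\ge c\,\frac h\delta=cr^2 .
\end{equation}

\emph{Step 3: a thick layer transports mass.} Let
$\psi(x)=\psi_1(x_1)\psi_2(x_2,\dots,x_d)$. Here $\psi_2\in C_c^\infty(V)$,
$0\le\psi_2\le1$, and $\psi_2=1$ on $V_1$. The function $\psi_1$ is odd and
continuous, equals $x_1$ on $[0,\ell]$, is affine on $[\ell,1]$, and vanishes on
$[1,\infty)$. For small $h$,
\[
  \abs\psi\le\ell,\qquad\abs{D^1_+\psi}\le1,\qquad
  \abs{D^2_+\psi}\le C\ell,\qquad
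  \norm{D^1_+\psi-\partial_{x_1}\psi}_1\le Ch,
\]
and $\abs{\partial_{x_1}\psi}\le2\ell$ where $\abs{x_1}>\ell$. Testing
\eqref{eq:bad} with $\psi$ gives
\[
  \int\psi\,\bigl(v(1)-v(0)\bigr)\,dx
  =\int_0^1\!\!\int\Bigl(F^1\bigl(v,v(\cdot+he_1)\bigr)D^1_+\psi
  -\frac1h|\partial^hv|^\alpha\partial^hv\,D^2_+\psi\Bigr)dx\,dt .
\]
By \eqref{eq:stationary}, the left-hand side is at least $-2\ell\mathcal E$. On
the right we replace $F^1$ by $f^1(v)$ and $D^1_+\psi$ by $\partial_{x_1}\psi$.
By the $BV$ bound, this costs $\cO(h)$. The last term is $\cO(\ell r^2)$ by
\eqref{eq:lowerflux}. Since $h\le r^3$, we arrive at
\begin{equation}\label{eq:moment}
  -2\ell\mathcal E\le\int_0^1\!\!\int f^1(v)\,\partial_{x_1}\psi\,dx\,dt+Cr^3 .
\end{equation}

Where $\abs{x_1}<\ell$, we have $\partial_{x_1}\psi=\psi_2\ge0$ and
$f^1(v)\le0$. On $\mathcal Z$, $\psi_2=1$ and $f^1(v)\le-7/32$. On the rest of
the support of $\psi$, $f^1(u)=0$, so that $\abs{f^1(v)}\le\abs{v-u}$. Hence the
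integral in \eqref{eq:moment} is at most
$-\frac7{32}\abs{\mathcal Z}+2\ell\mathcal E$. With \eqref{eq:thick} and
$\ell\le2r$, this gives
\[
  cr^2\le8r\mathcal E+Cr^3 .
\]
For small $h$ we conclude that $\mathcal E\ge c_Ir=c_Ih^\gamma$.
\end{proof}

\begin{proof}[Concluding the proof of Theorem~\ref{thm:lower}]
Part (i) is Lemma~\ref{lem:local} with $I=(0,1)$ and $W=W_{\ell(h)}$.

For (ii), let $I_n=(2^{-n},2^{1-n})$, $n\ge1$. Choose $h_n\le h_{I_n}$ so small
that $\ell_n:=\ell(h_n)\le\abs{I_n}$ and $n\,\varepsilon(h_n)\le c_{I_n}$. Put
$W=W_{\ell_n}$ on $I_n$. The total variation of $W$ is at most
$\sum_n(2\abs{I_n}+4\ell_n)\le6$, so \eqref{eq:data} defines a function
$u_0\in\mathcal U$. By Lemma~\ref{lem:local},
$\mathcal E_{h_n}(u_0)\ge n\,\varepsilon(h_n)h_n^\gamma$ for every $n$, and
$h_n\to0$.
\end{proof}

\appendix

\section{Well-posedness and time discretization}\label{app}

The following facts are standard; see \cite{CrandallMajda,CrandallTartar}. We
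include the proof because we apply them to several different operators.

\begin{lemma}\label{lem:app}
Let $\cM[v]=\sum_{k\in K_*}(Y_k[v]-Y_k[v](\cdot-hk))$, where the functions
$Y_k:\R^K\to\R$ are locally Lipschitz. Assume that $\cM[v](x)$ is nondecreasing
in $v(x+hl)$ for every $l\ne0$.
\begin{itemize}
\item[(i)] For all $v,w\in L^1\cap L^\infty$,
\[
  \int\sign(v-w)\bigl(\cM[v]-\cM[w]\bigr)\,dx\le0,\qquad
  \int v\,\cM[v]\,dx\le0 .
\]
\item[(ii)] For every $v(0)\in L^1\cap L^\infty$, the equation
$\partial_tv=\cM[v]$ has a unique solution in
$C^1([0,\infty);L^1\cap L^\infty)$. The solution operator is an $L^1$
contraction, and it preserves functions that are constant on the grid cells. The
quantities $\norm v_1$, $\norm v_\infty$, $\abs v_{BV}$ and
$\norm{\partial_tv}_1$ are nonincreasing in time.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $b>0$. For small $\tau$, the map $H=\mathrm{Id}+\tau\cM$ preserves order on
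functions bounded by $b$. It fixes constants, and $\int(Hv-Hw)=\int(v-w)$
whenever $v-w\in L^1$. Therefore, if $(v-w)^+\in L^1$,
\[
  \int(Hv-Hw)^+\,dx\le\int\bigl(H\max(v,w)-Hw\bigr)\,dx=\int(v-w)^+\,dx .
\]
So $H$ is an $L^1$ contraction of the closed convex set
$\mathcal C=\{v\in L^1:\abs v\le b\}$ into itself. Taking for $w$ a positive
constant, integrating over this constant, and treating the negative part in the
same way, we get $\norm{Hv}_2\le\norm v_2$. The two inequalities in (i) follow
from the convexity of the norms.

The differential equation is equivalent to
\[
  v(t)=e^{-t/\tau}v(0)+\frac1\tau\int_0^te^{-(t-s)/\tau}Hv(s)\,ds .
\]
With $b=\norm{v(0)}_\infty$, Picard iteration gives a unique global solution in
$\mathcal C$. It is constant on the cells if $v(0)$ is. The $L^1$ contraction
follows from (i). Comparing $v$ with zero, and with its translates in space and
in time, gives the remaining bounds.
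\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:time}]
We may assume that $h$ is small. Both time-discrete methods and the
semi-discrete method are $L^1$ contractions. By \eqref{eq:z0}, we may therefore
start all three from $z^0$, at a cost of $\cO(r)$. Let $v(t)$ be the resulting
semi-discrete solution. The estimates of Miyadera and \^Oharu
\cite{MiyaderaOharu} in the explicit case, and of Crandall and Liggett
\cite{CrandallLiggett} in the implicit case, state that
\[
  \norm{v^n-v(n\tau)}_1\le2\sqrt n\,\tau\norm{\cL[z^0]}_1 .
\]
As $\sqrt n\,\tau\le Ch$, it suffices to show that
$h^2\norm{\cL[z^0]}_1\le Crh$.

For $z=z^0$ we have $\abs{\Delta_k}\le Cr\delta$ by \eqref{eq:z0}.
Lemmas~\ref{lem:glaeser}(iii) and~\ref{lem:split} give
\[
  \Bigl\|h^2\cL[z^0]-\sum_k\mu_k(z^0)\Delta_k\Bigr\|_1
  \le Cr\sum_k\norm{\Delta_k}_1\le Crh .
\]
Moreover,
$\norm{\Delta_k-hk\cdot\pi_h\nabla(u_0\star\omega_r)}_1\le Ch^2/r$. Since
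$\sum_k\mu_kk=\cO(h)$, it follows that
$\norm{\sum_k\mu_k(z^0)\Delta_k}_1\le Ch^2/r\le Crh$.
\end{proof}

\end{document}
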